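\documentclass[12pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}
\numberwithin{prop}{section}
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lemma}[prop]{Lemma}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Haar}{Haar}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\fg}{\mathfrak g}
\newcommand{\cA}{\mathcal A}

\title{Mixed identities and spectral gap for generic elements of compact Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a compact connected simple Lie group and let $k>200$. We prove that for almost every $k$-tuple in $G$ there are constants $c,C>0$ such that
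\begin{enumerate}
\item The spectral gap of the tuple in the irreducible representation of highest weight $\lambda\neq0$ is at least $c\,(\log(2+\|\lambda\|))^{-13/\sqrt k}$.
\item Every element of $G$ is within $\delta$ of a word of length $C(\log(1/\delta))^{1+13/\sqrt k}$.
\end{enumerate}
As $k$ grows, both exponents tend to the values predicted by the spectral gap conjecture. The proof rests on an effective non-vanishing estimate for mixed words. We also disprove Naor's conjecture on random walks and mixed identities, by constructing an amenable group which is sharply mixed identity free.
\end{abstract}

\section{Introduction}

\subsection{Spectral gap for generic elements}

Let $G\subseteq\mathrm U(m)$ be a compact connected Lie group whose Lie algebra $\fg$ is simple. We measure distances in $G$ with the operator norm. A $k$-tuple $(g_i)$ in $G$ defines a probability measure
\[
\mu=\frac1{2k}\sum_i\bigl(\delta_{g_i}+\delta_{g_i^{-1}}\bigr).
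\]
For an irreducible unitary representation $\pi$ of highest weight $\lambda$, put $|\pi|=2+\|\lambda\|$ and let $\gap(\pi)$ be the smallest eigenvalue of $1-\pi(\mu)$. The tuple has a {\it spectral gap} if $\inf_{\pi\ne1}\gap(\pi)>0$. This is the archimedean form of super approximation.

Tuples with algebraic entries that generate a dense subgroup have a spectral gap. This was proved by Bourgain and Gamburd for $\SU(m)$ \cite{BG1,BG2} and by Benoist and de Saxc\'e in general \cite{BdS}. A conjecture going back to Gamburd, Jakobson and Sarnak \cite{GJS} predicts that almost every tuple has a spectral gap; see also \cite{Fi}. So far, however, the best bound for almost every tuple has been the one that holds for all tuples generating a dense subgroup:
\begin{equation}\label{eq:varju}
\gap(\pi)\geq c\,(\log|\pi|)^{-A}.
\end{equation}
It is due to Dolgopyat \cite{Do}, and to Varj\'u \cite{Va} with an exponent $1\le A\le 2$ depending on $G$. We show that the exponent becomes arbitrarily small for generic tuples of a large fixed size.

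\begin{theorem}\label{thm:main}
Let $k>200$. For Haar-almost every $k$-tuple in $G$ there is $c>0$ such that, for every nontrivial irreducible representation $\pi$,
\[
\gap(\pi)\geq c\,(\log|\pi|)^{-13/\sqrt k}.
\]
\end{theorem}

The exponent does not depend on $G$, and we have not tried to optimize the numerical constants. The conjecture itself asks for the exponent $0$ for every $k\ge2$, and we do not prove it.

\begin{cor}\label{cor:net}
Let $k>200$. For almost every $k$-tuple in $G$ there is $C$ such that, if $0<\delta<1/2$ and $n\geq C(\log(1/\delta))^{1+13/\sqrt k}$, then
\begin{enumerate}
\item The $n$-th convolution power of $\frac12(\delta_1+\mu)$ is within $\delta$ of the Haar measure in the Wasserstein metric.
\item Every element of $G$ is within $\delta$ of a word of length at most $n$.
\end{enumerate}
\end{cor}

Counting words shows that the exponent cannot be smaller than $1$ in either claim. For the first claim, \eqref{eq:varju} gives the exponent $1+A\geq2$; see \cite{Bo}. For the second, Kuperberg's version \cite{Ku} of the Solovay--Kitaev theorem gives any exponent larger than $1.4404\ldots$. His result holds for all dense subgroups and comes with an efficient algorithm, which ours does not.

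\subsection{Effective estimates for mixed words}

Over finite fields, transcendental entries can be handled by a random specialization. This is how Avni and Gelander prove their probabilistic super approximation theorem \cite[Theorem 1.5]{AG}; see also \cite{BB}. The point is that a nonzero polynomial of degree $n$ vanishes with probability $O(n/p)$, which is exponentially small when $n\asymp\log p$. The archimedean analog is false: a polynomial of degree $n$ can be smaller than $e^{-Cn}$ times its maximum on a set of measure $e^{-C}$. For this reason, the theorem of Kaloshin and Rodnianski \cite{KR} on generic pairs in $\SO(3)$ only separates the words of length $n$ by $e^{-Cn^2}$.

We get around this by choosing words in which the last generator occurs rarely. Such a word is a {\it mixed word} of small degree in that generator, and its constants are words of the same kind in the other generators.

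\begin{theorem}\label{thm:dioph}
For almost every $(g_0,\ldots,g_r)\in G^{r+1}$, the following holds for all large integers $K$ and all $1\le j\le r$. Put $N=K^j$, and let $b_1,\ldots,b_N$ be the elements
\[
ug_0u^{-1},\qquad u=g_j^{i_j}\cdots g_1^{i_1},\qquad 0\le i_1,\ldots,i_j<K,
\]
listed in the lexicographic order of $(i_j,\ldots,i_1)$. Then any two of the $3^N$ products
\[
b_1^{\epsilon_1}\cdots b_N^{\epsilon_N},\qquad \epsilon_i\in\{-1,0,1\},
\]
are at distance at least $\exp(-K^{j+2})$.
\end{theorem}

These words are very far from typical for the random walk. Nevertheless, we show in Lemma \ref{lem:pattern} that a lazy walk along {\it any} prescribed sequence of short words can be used to bound the gap from below. Theorem \ref{thm:dioph} supplies such walks that are spread out at certain scales, over which we have little control. We then use commutators to add these scales until we reach the scale $1/|\pi|$. This use of commutators comes from the Solovay--Kitaev argument, as in \cite{Do,Va}. No sum-product theorem is needed.

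\subsection{Naor's conjecture}

Our last result shows that, for abstract groups, well-chosen elements can be much better than random ones at violating mixed identities. Let $\Gamma$ be a finitely generated group. A mixed word is an element $w$ of $\Gamma*\langle x\rangle$, and $\|\cdot\|$ denotes word length. The group $\Gamma$ is {\it sharply MIF} (mixed identity free) if there is $C$ such that, for every $w\neq1$, some $\gamma\in\Gamma$ with $\|\gamma\|\le C\log(2+\|w\|)$ satisfies $w(\gamma)\ne1$.

Avni and Gelander proved that a finitely generated complex linear group without nontrivial mixed identities is sharply MIF, and that its simple random walk $(\gamma_n)$ satisfies
\begin{equation}\label{eq:naor}
\Pr\bigl(w(\gamma_n)=1\bigr)\le C\|w\|e^{-cn}\qquad\text{for all $w\ne1$ and $n\geq1$}.
\end{equation}
Naor conjectured that every sharply MIF group satisfies \eqref{eq:naor} for some $C,c>0$ \cite[Conjecture 1.3]{AG}.

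\begin{theorem}\label{thm:naor}
For every finitely generated group $H$ there is a finitely generated group $\Gamma=U\rtimes(H\times\mathbb Z^2)$, with $U$ locally nilpotent, such that
\begin{enumerate}
\item $\Gamma$ is sharply MIF.
\item The bound \eqref{eq:naor} fails for every finite symmetric generating set of $\Gamma$.
\end{enumerate}
\end{theorem}

Thus the conjecture fails both for amenable and for nonamenable groups. For $H=1$ the group $\Gamma$ is elementary amenable. An elementary amenable group without mixed identities was first constructed by Jacobson \cite{Ja}.

\section{Mixed words in compact groups}

In this section and the next, $C$ and $c$ denote positive constants that depend only on $G$ and may change from line to line.

\subsection{Sublevel sets}

A function from $G$ to a finite-dimensional normed space has {\it degree at most $n$} if it is given by a polynomial of degree at most $n$ in the entries of $g$ and $g^{-1}$. We need a standard Remez-type inequality; compare \cite{KR,ABRS}.

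\begin{lemma}\label{lem:remez}
If $P\neq0$ has degree at most $n$, where $n\geq1$, then for every $\tau>0$,
\[
\Haar\bigl\{g:\|P(g)\|\le\tau\max\nolimits_G\|P\|\bigr\}\le C\tau^{1/(Cn)}.
\]
\end{lemma}

\begin{proof}
Composing with a linear functional, we may assume that $P$ is scalar and that $|P(g_*)|=\max|P|=1$. Let $X\in\fg$ have operator norm $1$. The function $f(\zeta)=P(g_*e^{\zeta X})$ is a linear combination of exponentials $e^{ia\zeta}$ with $a\in[-n,n]$, and $|f|\le1$ on $\mathbb R$. By the Phragm\'en--Lindel\"of principle, $|f(\zeta)|\le e^{n|\zeta|}$ on $\mathbb C$.

We use Cartan's estimate \cite[Chapter I, Theorem 11]{Le}: if $f$ is holomorphic, $|f(0)|=1$, $|f|\le M$ on the disc $|\zeta|\le2eR$, and $0<\beta<1$, then
\[
\log|f(\zeta)|\ge-\Bigl(2+\log\frac{3e}{2\beta}\Bigr)\log M
\]
for all $|\zeta|\le R$ outside a family of discs whose radii sum to at most $4\beta R$. Choose $R$ so that $\exp$ maps the ball of radius $R$ in $\fg$ onto $G$. We get that $\{\zeta\in[0,R]:|f(\zeta)|\le\tau\}$ has length at most $C\tau^{1/(Cn)}$. Now integrate over $X$ in polar coordinates and use that $\exp$ is Lipschitz.
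\end{proof}

\subsection{Positive mixed words}

Fix an invariant inner product on $\fg$ and put $\bar d(x,y)=\|\Ad x-\Ad y\|$. Note that $\bar d(x,y)\le C\|x-y\|$. In the next lemma we substitute a rank one operator for the variable. This is a classical way of ruling out mixed identities; see \cite{GM}.

\begin{lemma}\label{lem:mixed}
Let $x_1,\ldots,x_K,x_1',\ldots,x_K'\in G$, let $1\le p\le K$, and suppose that $x_i=x_i'$ for all $i<p$. Then
\[
\max_{g\in G}\ \bar d\bigl(x_1gx_2g\cdots x_Kg,\ x_1'gx_2'g\cdots x_K'g\bigr)\ge C^{-K}\,\bar d(x_p,x_p').
\]
\end{lemma}

\begin{proof}
Cancelling the common prefix, we may assume that $p=1$. For an operator $T$ on $\fg_{\mathbb C}$, put
\[
P(T)=\Ad(x_1)T\cdots\Ad(x_K)T-\Ad(x_1')T\cdots\Ad(x_K')T,
\]
and let $M=\max_g\|P(\Ad g)\|$. Let $v_0$ be a unit highest weight vector of the irreducible representation $\fg_{\mathbb C}$. Choose $X$ in the Lie algebra of the maximal torus so that the largest eigenvalue $a$ of $-i\ad X$ has eigenspace $\mathbb Cv_0$.

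Let $y,y'\in G$, $v=\Ad(y)v_0$ and $u=\Ad(y')v_0$. The function $\zeta\mapsto P(\Ad(ye^{\zeta X}y'^{-1}))$ is a finite exponential sum whose norm is at most $M$ on $\mathbb R$. Its coefficients are mean values, so their norms are also at most $M$. The coefficient of $e^{iKa\zeta}$ is $P(vu^*)$. Applying this operator to $u$ gives
\begin{equation}\label{eq:rankone}
M\ge\dist\bigl(\Ad(x_1)v,\ \mathbb C\Ad(x_1')v\bigr)\prod_{i=2}^K|\langle\Ad(x_i)v,u\rangle|.
\end{equation}
For fixed $y$ and Haar-random $y'$, the logarithm of each factor in the product has expectation $\int_G\log|\langle\Ad(g)v_0,v_0\rangle|\,dg$, which is finite by Lemma \ref{lem:remez}. So for every $y$ there is $y'$ for which the product is at least $C^{-K}$.

By \eqref{eq:rankone}, it remains to show that the continuous function
\[
\varphi(x)=\max_{v\in\Ad(G)v_0}\dist(\Ad(x)v,\mathbb Cv)
\]
satisfies $\varphi(x)\ge c\,\bar d(x,1)$. The zero set of $\varphi$ is a proper closed normal subgroup, so it is the center. Both sides are invariant under the center, so it is enough to consider $x=e^Y$ with $Y$ small. Then $\varphi(e^Y)=\max_v\dist(\ad(Y)v,\mathbb Cv)+O(\|Y\|^2)$. The main term is a seminorm on $\fg$ whose kernel is a proper ideal, so it is a norm.
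\end{proof}

\subsection{Proof of Theorem \ref{thm:dioph}}

Fix $K$. Call the $3^{K^j}$ products in the theorem the products of level $j$, and call $g_0^{-1},1,g_0$ the products of level $0$. Let $\rho_j$ be the least $\bar d$-distance between two products of level $j$ with different exponent vectors. Almost surely $\rho_0>0$, and $\rho_0$ does not depend on $K$.

A product of level $j$ has the form
\[
x_1\cdot g_jx_2g_j^{-1}\cdots g_j^{K-1}x_Kg_j^{1-K}=(x_1g_jx_2g_j\cdots x_Kg_j)\,g_j^{-K},
\]
where the $x_i$ are products of level $j-1$. In particular, the $x_i$ do not depend on $g_j$. Condition on $g_0,\ldots,g_{j-1}$ and suppose that $\rho_{j-1}>0$. The $\bar d$-distance between two products of level $j$ is the norm of a function of $g_j$ of degree at most $2K$. By Lemma \ref{lem:mixed}, its maximum is at least $C^{-K}\rho_{j-1}$. Lemma \ref{lem:remez} and a union bound over the $9^{K^j}$ pairs give
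\[
\Pr\bigl(\rho_j<\tau C^{-K}\rho_{j-1}\bigr)\le 9^{K^j}C\tau^{1/(CK)}.
\]
For $\tau=\exp(-3CK^{j+1})$ the right-hand side is $C(9/e^3)^{K^j}$, which is summable in $K$. By the Borel--Cantelli lemma, almost surely, for all large $K$ and all $1\le j\le r$,
\[
\rho_j\ge\rho_{j-1}\exp(-CK^{j+1}).
\]
The theorem follows by multiplying these inequalities. \qed

\section{Spectral gap}

We write the convolution of measures as a product, $\check\nu$ for the image of $\nu$ under inversion, and $z^y$ for $y^{-1}zy$. The measures denoted by $\sigma,\eta,\nu,\theta$ are finitely supported.

\subsection{Lazy walks along a sequence}

For a symmetric probability measure $\sigma$ and $t\in[\frac12,1]$, put
\[
\sigma^{(t)}=\bigl(1-\tfrac t2\bigr)\delta_1+\tfrac t2\sigma.
\]

\begin{lemma}\label{lem:pattern}
Let $\pi$ be a unitary representation, let $\xi$ be a unit vector, and let $\sigma_1,\ldots,\sigma_N$ be symmetric probability measures. Put $E=\sum_i\langle(1-\pi(\sigma_i))\xi,\xi\rangle$. Then there is $t\in[\frac12,1]$ such that
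\[
\bigl\|\pi\bigl(\sigma_N^{(t)}\cdots\sigma_1^{(t)}\bigr)\bigr\|\ge e^{-C(1+E)}.
\]
\end{lemma}

The first half of the proof is the noncommutative union bound of quantum information theory \cite{Se,Ga,AAV}, which is useful when $E$ is small. The second half extends it to all $E$.

\begin{proof}
Put $D_i=\frac12(1-\pi(\sigma_i))$, so that $0\le D_i\le1$ and $\pi(\sigma_i^{(t)})=1-tD_i$. Consider the polynomial
\[
F(t)=\langle(1-tD_N)\cdots(1-tD_1)\xi,\xi\rangle .
\]
If $t\in\mathbb C$ and $|t-1|\le1$, then $\|1-tD_i\|\le1$ by the spectral theorem, so $|F(t)|\le1$.

Let $t_0=1/(4+4E)$, $\xi_0=\xi$ and $\xi_i=(1-t_0D_i)\xi_{i-1}$. Then
\[
t_0\langle D_i\xi_{i-1},\xi_{i-1}\rangle\le\|\xi_{i-1}\|^2-\|\xi_i\|^2,
\]
and the right-hand sides sum to at most $1$. By the Cauchy--Schwarz inequality,
\[
|1-F(t_0)|=\Bigl|\sum_it_0\langle D_i\xi_{i-1},\xi\rangle\Bigr|\le\Bigl(\sum_it_0\langle D_i\xi,\xi\rangle\Bigr)^{1/2}\le\frac12.
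\]

Let $\omega(t)$ be the harmonic measure of the slit $[\frac12,1]$ in the domain $\{|t-1|<1\}\smallsetminus[\frac12,1]$. This domain contains the disc $|t-\frac14|<\frac14$, so Harnack's inequality gives $\omega(t_0)\ge2t_0\,\omega(\frac14)$. By the two-constants theorem,
\[
\frac12\le|F(t_0)|\le\Bigl(\max_{[1/2,1]}|F|\Bigr)^{\omega(t_0)}.
\]
Hence $\max_{[1/2,1]}|F|\geq e^{-C/t_0}$.
\end{proof}

\subsection{Mixing measures}

A probability measure $\eta$ is {\it $W$-mixing} if
\[
\Bigl|\int f\,d\eta-\int f\,d\Haar\Bigr|\le e^{-W}\Lip(f)
\]
for every Lipschitz function $f:G\to\mathbb R$. The same inequality then holds for operator-valued functions. If $\eta$ is $W$-mixing, then so are $\check\eta$ and $\nu\eta\nu'$, for all probability measures $\nu,\nu'$.

Given a tuple that generates a dense subgroup, let $\gamma(\Lambda)>0$ be the minimum of $1$ and of the numbers $\gap(\pi)$ with $\pi\ne1$ and $\log|\pi|\le\Lambda$. The following lemma is standard; compare \cite{HRC,Bo}.

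\begin{lemma}\label{lem:mixing}
There is $C_1=C_1(G)$ such that, if $W\geq C_1$, $t\in[\frac12,1]$ and $n\ge C_1W/\gamma(C_1W)$, then $(\mu^{(t)})^n$ is $W$-mixing.
\end{lemma}

\begin{proof}
Put $\eta=(\mu^{(t)})^n$ and $T=\lceil e^{3W}\rceil$. Let $\kappa$ be the probability density on $G$ proportional to $(m+\operatorname{Re}\tr g)^T$. It is a linear combination of characters of representations with $|\pi|\le CT$, and $\int\|g-1\|\kappa(g)\,dg\le CT^{-1/2}$ by Laplace's method. So replacing $\eta$ by $\eta*\kappa$ changes the integral of $f$ by at most $CT^{-1/2}\Lip(f)$.

We have $\|\pi(\eta)\|\le e^{-n\gap(\pi)/4}$. If $C_1$ is large, the Plancherel formula gives
\[
\|\eta*\kappa-1\|_2^2\le\sum_{\pi\ne1,\ |\pi|\le CT}(\dim\pi)^2\|\pi(\eta)\|^2\le T^Ce^{-C_1W/2}\le e^{-4W}.
\]
The total error is at most $(Ce^{-3W/2}+2e^{-2W})\Lip(f)\le e^{-W}\Lip(f)$.
\end{proof}

\subsection{Spread measures}

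A probability measure $\sigma$ is {\it $(s,w,h)$-spread} if it is supported in a closed ball of radius $e^{-s}/4$, and two independent samples $x,x'$ from $\sigma$ satisfy
\[
\Pr\bigl(\|x-x'\|\le e^{-s-w}\bigr)\le e^{-h}.
\]
We call $s$ the scale of $\sigma$. The property is preserved by inversion, by increasing $w$, and by decreasing $h$.

\begin{lemma}\label{lem:decompose}
Let $N$ be large and let $3\le w\le N\le M$. Let $\nu$ be a probability measure whose atoms have mass at most $(3/4)^N$ and are at distance at least $e^{-M}$ from one another. Then
\[
\nu=\nu_0+\sum_ip_i\sigma_i,
\]
where $\nu_0\geq0$ has mass at most $e^{-N/10}$, $p_i>0$, and $\sigma_i$ is $(s_i,w,Nw/(40M))$-spread for some $s_i$ with $N/(20\dim G)\le s_i\le M$.
\end{lemma}

\begin{proof}
Let $\nu'$ be the restriction of $\nu$ to a set of measure at least $e^{-N/10}$. Let $q(s)$ be the largest $\nu'$-mass of a closed ball of radius $e^{-s}/4$, and put $s_0=N/(20\dim G)$. Covering $G$ by balls gives $q(s_0)\ge ce^{-3N/20}$. For $s\ge M$ a ball contains at most one atom, so
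\[
q(s)\le(3/4)^N\le e^{-N/10}q(s_0).
\]
One passes from $s_0$ to a point beyond $M$ in at most $4M/w$ steps of size $w/2$. Hence there is $s\in[s_0,M]$ with $q(s+w/2)\le e^{-Nw/(40M)}q(s)$. Since $e^{-s-w}\le e^{-s-w/2}/4$, the normalized restriction of $\nu'$ to a ball that realizes $q(s)$ is spread as required.

Start with $\nu'=\nu$, remove this ball, and repeat. The process stops because the support is finite.
\end{proof}

\subsection{Adding scales}

\begin{lemma}\label{lem:local}
If $z,u\in G\smallsetminus\{1\}$ are close enough to $1$, then:
\begin{enumerate}
\item\label{item:comm} For every $\tau>0$, we have $\Haar\{y:\|z^yu-uz^y\|\le\tau\|z-1\|\|u-1\|\}\le C\tau^c$.
\item\label{item:char} For every irreducible $\pi$, we have $\bigl\|\int_G\pi(z^y)\,dy\bigr\|\le C(|\pi|\,\|z-1\|)^{-c}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $z=e^X$ and $u=e^Y$ with $X,Y$ small.

$(1)$ We have $z^yu-uz^y=[X^y,Y]+O\bigl(\|X\|\|Y\|(\|X\|+\|Y\|)\bigr)$. The conjugates of $X$ span $\fg$, and $\fg$ has no center, so $\max_y\|[X^y,Y]\|\ge c\|X\|\|Y\|$ by compactness. Now apply Lemma \ref{lem:remez} to the function $y\mapsto z^yu-uz^y$, which has degree at most $2$.

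$(2)$ By Schur's lemma, the integral is the scalar $\tr\pi(z)/\dim\pi$. Kirillov's character formula \cite[Chapter 5]{Ki} states that
\[
p(X)\,\frac{\tr\pi(e^X)}{\dim\pi}=\int_Ge^{i\langle\lambda+\varrho,\,\Ad(y)X\rangle}\,dy,
\]
where $\lambda$ is the highest weight, $\varrho$ is half the sum of the positive roots, and $p$ is a continuous function, independent of $\pi$, with $p(0)=1$. Note that $\|\lambda+\varrho\|\ge c|\pi|$.

For unit vectors $A,B\in\fg$, the function $y\mapsto\langle A,\Ad(y)B\rangle$ is analytic and nonconstant. So at every point one of its derivatives of positive order is nonzero. By compactness, this order is bounded and the derivative is bounded below, uniformly in $A,B,y$. After a partition of unity, van der Corput's estimate \cite[Chapter VIII, Proposition 5]{St} bounds the oscillatory integral by $C(\|\lambda+\varrho\|\|X\|)^{-c}$.
\end{proof}

Fix an irreducible representation $\pi$ and a number $W$. Let $S$ be a finite set of positive numbers. A {\it chain of type $(S,w,h)$} is a convolution
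\[
\theta=\eta_0\sigma_1\eta_1\cdots\sigma_l\eta_l,
\]
where every $\eta_i$ is $W$-mixing, $\sigma_i$ is $(s_i,w,h)$-spread, and $S\subseteq\{s_1,\ldots,s_l\}$. Define
\[
\alpha(S,w,h)=\sup\{\|\pi(\theta)\|:\theta\text{ is a chain of type }(S,w,h)\}.
\]
In the next two lemmas we assume that
\begin{equation}\label{eq:range}
\min S\ge C_2,\qquad C_2\le h\le w/C_2,\qquad w\le W/2,
\end{equation}
where $C_2=C_2(G)$ is sufficiently large.

\begin{lemma}\label{lem:add}
For all $s,s'\in S$, possibly equal,
\[
\alpha(S,w,h)^6\le\alpha\bigl(S\cup\{s+s'\},3w,h/2\bigr)+3e^{-h/2}.
\]
\end{lemma}

\begin{proof}
Let $\theta$ be a chain of type $(S,w,h)$. We have $\|\pi(\theta\check\theta\theta)\|=\|\pi(\theta)\|^3$. Pick a factor $\sigma$ of scale $s$ in the first copy of $\theta$ and a factor $\sigma'$ of scale $s'$ in $\check\theta$. The part $\eta$ between them is $W$-mixing, and the part $\theta'$ to the right of $\sigma'$ is a chain of type $(S,w,h)$. Dropping the part to the left of $\sigma$, we get
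\[
\|\pi(\theta)\|^3\le\|\pi(\sigma\eta\sigma'\theta')\|.
\]

Let $x,x'\sim\sigma$, $y\sim\eta$ and $v,v'\sim\sigma'$ be independent, and put $z=x'^{-1}x$. For every vector $\zeta$, convexity gives
\begin{equation}\label{eq:CS}
\|\pi(\sigma\eta\sigma')\zeta\|^2\le\mathbb E\,\|\pi(\sigma)\pi(yv)\zeta\|^2=\mathbb E\,\langle\pi(z^{yv})\zeta,\zeta\rangle .
\end{equation}
Let $\sigma_{z,y}$ be the law of $z^{yv}$ given $z$ and $y$. Taking $\zeta=\pi(\theta')\xi$ with $\|\xi\|=1$, we obtain
\[
\|\pi(\theta)\|^6\le\mathbb E\,\|\pi(\check\theta'\sigma_{z,y}\theta')\|.
\]
If $\sigma_{z,y}$ is $(s+s',3w,h/2)$-spread, then $\check\theta'\sigma_{z,y}\theta'$ is a chain of type $(S\cup\{s+s'\},3w,h/2)$. It is therefore enough to show that this fails with probability at most $3e^{-h/2}$.

For arbitrary $v,v'\in G$ and $u=vv'^{-1}$,
\begin{equation}\label{eq:conj}
\|z^{yv}-z^{yv'}\|=\|z^yu-uz^y\|\le2\|z-1\|\|v-v'\|.
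\end{equation}
Since $\|z-1\|\le e^{-s}/2$, the measure $\sigma_{z,y}$ is always supported in a ball of radius $e^{-s-s'}/4$.

Outside an event of probability $2e^{-h}$, we have $\|z-1\|>e^{-s-w}$ and $\|u-1\|>e^{-s'-w}$. Fix such $z$ and $u$. The function
\[
\psi(y)=\frac{\|z^yu-uz^y\|}{\|z-1\|\|u-1\|}
\]
is $4$-Lipschitz. Apply the mixing property of $\eta$ to $\min\{1,\max\{0,2-e^w\psi\}\}$. By Lemma \ref{lem:local}(\ref{item:comm}) and \eqref{eq:range},
\[
\eta\{\psi\le e^{-w}\}\le Ce^{-cw}+4e^{w-W}\le e^{-h}.
\]
Together with \eqref{eq:conj}, this gives
\[
\Pr\bigl(\|z^{yv}-z^{yv'}\|\le e^{-s-s'-3w}\bigr)\le3e^{-h}.
\]
By Markov's inequality, the conditional probability of this event given $(z,y)$ exceeds $e^{-h/2}$ with probability at most $3e^{-h/2}$.
\end{proof}

\begin{lemma}\label{lem:target}
If $S$ contains a number $s$ with $\log|\pi|-W/2\le s\le\log|\pi|-2w$, then $\alpha(S,w,h)\le2e^{-h/2}$.
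\end{lemma}

\begin{proof}
A chain $\theta$ of type $(S,w,h)$ contains consecutive factors $\sigma\eta$, where $\sigma$ has scale $s$ and $\eta$ is $W$-mixing. With $z$ as above, the computation in \eqref{eq:CS} gives
\[
\|\pi(\theta)\|^2\le\|\pi(\sigma\eta)\|^2\le\mathbb E\,\Bigl\|\int\pi(z^y)\,d\eta(y)\Bigr\|.
\]
The representation $\pi$ is $C|\pi|$-Lipschitz. By \eqref{eq:conj}, the function $y\mapsto\pi(z^y)$ has Lipschitz constant at most $C|\pi|e^{-s}\le Ce^{W/2}$. So we may replace $\eta$ by the Haar measure at a cost of $Ce^{-W/2}$. Outside an event of probability $e^{-h}$ we have $|\pi|\,\|z-1\|\ge|\pi|e^{-s-w}\ge e^w$. By Lemma \ref{lem:local}(\ref{item:char}) and \eqref{eq:range},
\[
\|\pi(\theta)\|^2\le e^{-h}+Ce^{-W/2}+Ce^{-cw}\le2e^{-h}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Put $r=k-1\geq200$ and $J=\lceil6\sqrt r\rceil$, so that $85\le J\le r/2$. Almost every tuple generates a dense subgroup \cite{Au}. Fix such a tuple $(g_0,\ldots,g_r)$ which also satisfies the conclusion of Theorem \ref{thm:dioph}.

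Let $\pi$ be irreducible and suppose that $\Lambda=\log|\pi|$ is large, in terms of $G$ and the tuple. Set
\[
K=\lceil\Lambda^{1/r}\rceil,\qquad W=K^{r-J+3},\qquad w=WK^{-16},\qquad h=WK^{-19}.
\]
Then $\Lambda\le K^r\le2\Lambda$ and $KW<\Lambda$. We will prove that
\begin{equation}\label{eq:recursion}
\gap(\pi)\ge K^{-56}\min\{K^{-J},\ \gamma(KW)\}.
\end{equation}

\subsubsection{The walk}

Let $t\in[\frac12,1]$. Put $n=\lceil C_1W/\gamma(KW)\rceil$ and $\eta=(\mu^{(t)})^n$. By Lemma \ref{lem:mixing}, $\eta$ is $W$-mixing. For $r-J\le j\le r$, let $b_1,\ldots,b_{K^j}$ be the sequence in Theorem \ref{thm:dioph}, and let $\nu_j$ be the convolution, in this order, of the measures $\bigl(\frac12\delta_{b_i}+\frac12\delta_{b_i^{-1}}\bigr)^{(t)}$. Define
\[
\Theta_t=\eta\,\nu_{r-J}\,\eta\,\nu_{r-J+1}\,\eta\cdots\nu_r\,\eta .
\]

By Theorem \ref{thm:dioph}, the measure $\nu_j$ satisfies the assumptions of Lemma \ref{lem:decompose} with $N=K^j$ and $M=K^{j+2}$. Decompose every $\nu_j$ and expand the product. Apart from a part of mass at most $(J+1)\exp(-WK^{-3}/10)$, the measure $\Theta_t$ is a positive combination of chains of types $(S,w,h)$, where
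\begin{equation}\label{eq:scales}
S=\{s_{r-J},\ldots,s_r\},\qquad K^{j-1}\le s_j\le K^{j+2}.
\end{equation}

\subsubsection{An upper bound for the norm}

Fix $S$ as in \eqref{eq:scales}. Divide $\Lambda-W/4$ by $s_r$, divide the remainder by $s_{r-1}$, and so on. This gives integers $0\le m_j\le K^4$ such that $s=\sum_jm_js_j$ satisfies
\begin{equation}\label{eq:target}
\Lambda-W/4-W/K\le s\le\Lambda-W/4,
\end{equation}
because the last remainder is less than $s_{r-J}\le W/K$.

We reach $s$ from $S$ by a short sequence of additions, using the method of Straus \cite{Str}. First form all the subset sums of $s_{r-J},\ldots,s_r$, which takes at most $2^{J+1}$ additions. The binary expansions of the $m_j$ express $s$ as $\sum_{0\le i\le4\log_2K}2^ia_i$, where each $a_i$ is a subset sum or zero. Horner's rule evaluates this with at most two additions for each $i$. Since $K$ is large, the total number $\ell$ of additions is at most $9\log_2K$. Hence
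\[
2^\ell\le K^9,\qquad3^\ell\le K^{15},\qquad6^\ell\le K^{24}.
\]

We have obtained sets $S=S_0\subseteq\cdots\subseteq S_\ell$ with $s\in S_\ell$, where $S_{i+1}$ consists of $S_i$ and one sum of two elements of $S_i$. Put
\[
\alpha_i=\alpha(S_i,3^iw,2^{-i}h),\qquad h_*=WK^{-28}.
\]
For all $i\le\ell$ we have $3^iw\le W/K$ and $h_*\le2^{-i}h\le wK^{-3}$, so \eqref{eq:range} holds at every step. By \eqref{eq:target} and Lemmas \ref{lem:target} and \ref{lem:add},
\[
\alpha_\ell\le2e^{-h_*/2},\qquad\alpha_i^6\le\alpha_{i+1}+3e^{-h_*/2}.
\]
Downward induction gives $\alpha_i\le2\exp(-6^{i-\ell}h_*/2)$, so $\alpha_0\le2\exp(-WK^{-52}/2)$. Summing over the decomposition of $\Theta_t$, and using $W\geq K^{100}$, we conclude that
\begin{equation}\label{eq:upper}
\|\pi(\Theta_t)\|\le\exp(-WK^{-53})\qquad\text{for all }t\in[\tfrac12,1].
\end{equation}

\subsubsection{A lower bound for the norm}

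Let $\xi$ be a unit vector with $\langle(1-\pi(\mu))\xi,\xi\rangle=\gap(\pi)$. Then $\|\pi(g_i)\xi-\xi\|^2\le2k\gap(\pi)$ for all $i$. We apply Lemma \ref{lem:pattern} to the lazy steps that make up $\Theta_t$.

There are $(J+2)n$ steps $\mu^{(t)}$, and each contributes $\gap(\pi)$ to $E$. There are at most $2K^r$ other steps. Each of them comes from a word $b$ of length at most $2rK$ and contributes
\[
\tfrac12\|\pi(b)\xi-\xi\|^2\le4r^2kK^2\gap(\pi).
\]
Since $K$ is large,
\[
E\le\gap(\pi)\Bigl(K^{r+3}+\frac{KW}{\gamma(KW)}\Bigr)=W\gap(\pi)\Bigl(K^J+\frac K{\gamma(KW)}\Bigr).
\]
On the other hand, Lemma \ref{lem:pattern} and \eqref{eq:upper} give $C(1+E)\ge WK^{-53}$, so $E\ge WK^{-54}$. This proves \eqref{eq:recursion}.

\subsubsection{Induction}

Put $\epsilon=2J/r$. Then $\epsilon\le13/\sqrt k<1$ and $\epsilon(J-4)\ge72-48/\sqrt r>57$. Choose $0<c_0\le1$ so that
\begin{equation}\label{eq:goal}
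\gap(\pi)\ge c_0(\log|\pi|)^{-\epsilon}
\end{equation}
holds for the finitely many nontrivial $\pi$ to which the argument above does not apply. We prove \eqref{eq:goal} for the others by induction on $|\pi|$. Since $KW<\Lambda$, the induction hypothesis gives
\[
\gamma(KW)\ge c_0K^{-\epsilon(r-J+4)}\ge c_0K^{57-2J}.
\]
Also $K^{-J}\ge K^{57-2J}$. By \eqref{eq:recursion},
\[
\gap(\pi)\ge c_0K^{1-2J}\ge c_0K(2\Lambda)^{-\epsilon}\ge c_0\Lambda^{-\epsilon}.
\]
This proves \eqref{eq:goal} and the theorem. \qed

\begin{proof}[Proof of Corollary \ref{cor:net}]
The first claim follows from Theorem \ref{thm:main} and Lemma \ref{lem:mixing} with $t=1$. For the second, let $f$ be the distance to the set of words of length at most $n$. It is $1$-Lipschitz and vanishes on the support of the walk, whereas $\int f\,d\Haar\ge c(\max f)^{1+\dim G}$. Apply the first claim with $c\,\delta^{1+\dim G}$ in place of $\delta$.
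\end{proof}

\section{Sharply MIF groups}

\subsection{The construction}

We use units of a monomial algebra, in the tradition of Magnus and Golod. Let $I=\mathbb Z\times H$, and call the first coordinate of $i\in I$ its {\it height}. Consider monomials in noncommuting variables $e_i$, $i\in I$. The {\it span} of a nonempty monomial is the largest difference between the heights of two of its letters. A monomial is {\it admissible} if adjacent letters are distinct and every nonempty block of consecutive letters satisfies
\[
\text{length}\le2^{1+\text{span}}.
\]
The inadmissible monomials span an ideal of the free algebra $\mathbb Q\langle e_i:i\in I\rangle$. Let $\cA$ be the quotient. It is graded by length, and the admissible monomials form a basis.

Since $e_i^2=0$, we have $(1+se_i)(1+s'e_i)=1+(s+s')e_i$. Let $U$ be the group generated by the elements $1+se_i$ with $s\in\mathbb Z[\frac12]$ and $i\in I$. Let $U_R$ be the subgroup generated by those for which the height of $i$ lies in $[-R,R]$. An admissible monomial in these letters has length at most $2^{2R+1}$, so $U_R$ is nilpotent of class at most $2^{2R+1}$. In particular, $U$ is locally nilpotent.

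The group $I$ acts on $\cA$ by left translation of the indices. This action commutes with the automorphism $d$ defined by $d(e_i)=2e_i$. Put
\[
Q=I\times\langle d\rangle\cong H\times\mathbb Z^2,\qquad\Gamma=U\rtimes Q.
\]
We view $\Gamma$ as a group of units in the skew group ring $\cA\rtimes Q$. For $p\in\mathbb Z$, write $e_p$ for $e_{(p,1)}$.

The group $\Gamma$ is generated by $a=1+e_0$, which has infinite order, and by a finite generating set of $Q$. We measure lengths with respect to these generators. An element of length $n$ has the form $uq$, where $q\in Q$ and $u\in U$ has degree at most $n$. Since $d(1+se_0)d^{-1}=1+2se_0$, the binary expansion of $s$ shows that
\begin{equation}\label{eq:distortion}
\|1+se_p\|=O\bigl(|p|+\log(2+s)\bigr)\qquad\text{for all integers }s\ge0.
\end{equation}

\subsection{Nonvanishing}

Fix $n\ge1$ and put $D=\lceil\log_2(100n)\rceil$. The definition of admissibility has the following immediate consequence.

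\begin{lemma}\label{lem:concat}
Consider a concatenation of nonempty admissible monomials of total length at most $100n$. If the heights of the two letters at each junction differ by at least $D$, then the concatenation is admissible.
\end{lemma}

Let $s_1,s_2,s_3$ be central variables, and put
\[
y=(1+s_1e_D)(1+s_2e_{3D})(1+s_3e_{5D}).
\]
Note that $y^{-1}$ is also a polynomial in these variables.

\begin{lemma}\label{lem:nonzero}
If $c\in\Gamma\smallsetminus\{1\}$ has length at most $n$, then $e_0y^{-1}cye_0\ne0$.
\end{lemma}

\begin{proof}
Write $c=uq$ with $u\in U$ and $q=id^l$, where $i\in I$. Then
\[
e_0y^{-1}cye_0=2^lAq,\qquad A=e_0\,y^{-1}u\,q(y)\,e_i.
\]
If $i$ is not the identity of $I$, then the term of lowest degree in $A$ is the admissible monomial $e_0e_i$. If $i$ is the identity and $l\ne0$, then the term of lowest degree in the coefficient of $s_1$ is $(2^l-1)e_0e_De_0\ne0$.

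Finally, suppose that $q=1$. Then $u\ne1$, so some nonempty admissible monomial $v$ of length at most $n$ occurs in $u$. One of the numbers $p\in\{D,3D,5D\}$ is at distance at least $D$ from the heights of both the first and the last letter of $v$. If $s_j$ is the corresponding variable, the coefficient of $s_j^2$ in $A$ is $-e_0e_pue_pe_0$. This is nonzero, because $e_0e_pve_pe_0$ is admissible by Lemma \ref{lem:concat}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:naor}}

$(1)$ Let $w\ne1$ be a mixed word of length at most $n$. We may assume that $w\notin\Gamma$. Put $w'(x)=w(xax^{-1})$. Each syllable $x^j$ of $w$ turns into $xa^jx^{-1}$, so
\[
w'(x)=c_0x^{\pm1}c_1x^{\pm1}\cdots x^{\pm1}c_M,
\]
where $2\le M\le2n$, the constants $c_1,\ldots,c_{M-1}$ are nontrivial, and $\sum_j\|c_j\|\le n$. Let $s$ be a fourth central variable and substitute
\[
x=y\,(1+se_0)(1+se_D)(1+se_0)\,y^{-1}.
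\]
Both $x$ and $x^{-1}$ have degree $3$ in $s$, with leading coefficient $\pm ye_0e_De_0y^{-1}$. Up to invertible factors on the two sides, the coefficient of $s^{3M}$ in $w'(x)$ is therefore
\begin{equation}\label{eq:top}
e_0e_DB_1e_DB_2\cdots B_{M-1}e_De_0,\qquad B_j=e_0y^{-1}c_jye_0.
\end{equation}
By Lemma \ref{lem:nonzero}, every $B_j$ is nonzero.

Move all the elements of $Q$ in \eqref{eq:top} to the right. What remains is a product of nonzero elements of $\cA[s_1,s_2,s_3]$, of total degree at most $n+9M+2\le100n$ in the $e_i$. Every junction is a translate of $e_0e_D$ or of $e_De_0$. Write each factor in terms of admissible monomials and multiply in the free algebra over $\mathbb Q[s_1,s_2,s_3]$. The result is nonzero, since the free algebra is a domain. By Lemma \ref{lem:concat}, all its monomials are admissible. Hence \eqref{eq:top} is nonzero.

It follows that $w'(x)-1$ is a nonzero polynomial in $s,s_1,s_2,s_3$, of degree at most $6n$ in each variable. So it is nonzero at some point of $\{0,1,\ldots,6n\}^4$. At this point $\gamma=xax^{-1}$ is an element of $\Gamma$ with $w(\gamma)\ne1$. By \eqref{eq:distortion}, $\|\gamma\|=O(\log(2+n))$.

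\medskip
$(2)$ Let $X$ be a finite symmetric generating set of $\Gamma$, and choose $R_0$ such that the $U$-components of its elements lie in $U_{R_0}$. The height defines a surjective homomorphism $\Gamma\to\mathbb Z$. It maps $(\gamma_n)$ to a nondegenerate symmetric random walk with bounded steps. If this walk stays in $[-R,R]$ up to time $n$, then $\gamma_na\gamma_n^{-1}\in U_{R+R_0}$. In that case $w_R(\gamma_n)=1$, where
\[
w_R(x)=[\cdots[[xax^{-1},a],a],\ldots,a]
\]
has $2^{2(R+R_0)+1}$ commutators. The word $w_R$ is nontrivial, because $a$ and $xax^{-1}$ freely generate a free subgroup of $\Gamma*\langle x\rangle$.

By Donsker's theorem there is $p_0>0$ such that, for all large $R$, the walk on $\mathbb Z$ started anywhere in $[-R/2,R/2]$ stays in $[-R,R]$ for $R^2$ steps and ends in $[-R/2,R/2]$ with probability at least $p_0$. Hence
\[
\Pr\bigl(w_R(\gamma_n)=1\bigr)\ge p_0^{1+n/R^2}\qquad\text{for all }n.
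\]
Given $c>0$, choose $R$ with $R^{-2}\log(1/p_0)<c$ and let $n\to\infty$. This contradicts \eqref{eq:naor}. \qed

\end{document}
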